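\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}

\title[Critical Points on Cayley Graphs]{Critical Points of Percolation and\\ Self-avoiding Walk on Cayley Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study which numbers are critical points of lattice models on Cayley graphs. We prove that every sufficiently small positive number is the bond percolation threshold of a Cayley graph, and that this graph can have the least degree allowed by comparison with a regular tree. The same is true for site percolation thresholds and for reciprocals of connective constants. We also show that for every $d\ge4$ each of these three parameters takes, on $d$-regular Cayley graphs, all values in an interval with left endpoint $1/(d-1)$. The proofs build sets of relators in a way that resembles the scale-by-scale construction of Toeplitz configurations with prescribed entropy.
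\end{abstract}

\section{Introduction}
Random processes on an infinite Cayley graph $\Gamma$ attach to it real numbers which mark their phase transitions. The best known is the \emph{bond percolation threshold}
\[
p_c^{\rm bond}(\Gamma)=\sup\{p\in[0,1]:\PP_p(\text{the cluster of the identity is infinite})=0\},
\]
where $\PP_p$ keeps each edge independently with probability $p$. Keeping vertices instead of edges gives the \emph{site threshold} $p_c^{\rm site}(\Gamma)$. A third such number is the \emph{connective constant} $\mu(\Gamma)$, the exponential growth rate of the number of self-avoiding paths from the identity. Percolation on general Cayley graphs has been studied intensively since the paper of Benjamini and Schramm \cite{BS}. We are concerned with the inverse problem: which real numbers occur as $p_c^{\rm bond}$, $p_c^{\rm site}$ or $\mu$?

Martineau \cite{Ma} proved that the set of connective constants of Cayley graphs contains a Cantor set. Kassabov and Pak \cite{KP} proved that $4$-regular Cayley graphs have continuum many bond and site thresholds, which settled the question of whether a threshold can be transcendental. Not every number occurs: by a theorem of Panagiotis and Severo \cite{PS}, the thresholds different from $1$ are bounded away from $1$. As far as we know, it has remained open whether any of the three sets of values contains an interval, or even has positive Lebesgue measure.

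We show that all three contain intervals. There is $p_0>0$ such that every $p\in(0,p_0]$ is the bond threshold of a Cayley graph of degree $\lceil1/p\rceil+1$, and likewise for $p_c^{\rm site}$ and $1/\mu$ (Theorem~\ref{thm:small}). A smaller degree is impossible. In particular, every sufficiently large real number is a connective constant. We also prove that for each $d\ge4$ the values of each of $p_c^{\rm bond}$, $p_c^{\rm site}$ and $1/\mu$ on $d$-regular Cayley graphs contain an interval $[1/(d-1),1/(d-1)+\eps_d]$ (Theorem~\ref{thm:degree}). For $d=4$ this strengthens the percolation part of \cite[Theorem 1.1]{KP}.

The strategy has a parallel in the work of {\L}\k{a}cka and Straszak \cite{LaS}, which extends that of Downarowicz and Iwanik \cite{DI}. They obtain Toeplitz configurations of prescribed entropy from two ingredients. First, entropy changes little when a configuration is modified on a set of small upper Banach density. Second, any prescribed density can be reached by filling in cosets greedily, one scale after another. In our setting the configuration records which relators are imposed, and density is replaced by a weighted count of the new cycles through a vertex.

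One difficulty is new. A coset splits exactly into smaller cosets, whereas the effect of a relator on a critical point can only be estimated. We therefore make consecutive scales overlap: all relators of one length together have a larger effect than any single relator of the preceding length. The relators are taken from a small cancellation family, a device used by Erschler \cite{Er} to produce continuum many growth rates. Free products, whose critical points were computed in \cite{Ko,GM}, let us make all estimates in a subcritical regime.

\section{Notation, Models and Setting}
A \emph{tree group} $F$ is a free product of finitely many copies of $\Z$ and $\Z/2\Z$. We denote its standard symmetric generating set by $S$ and call $k=|S|$ its \emph{degree}. Its Cayley graph is the $k$-regular tree. Elements of $F$ are identified with reduced words, $|w|$ is the length of $w$, and $1$ is the empty word. The \emph{parent} of $w\ne1$ is obtained by deleting its last letter.

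A normal subgroup $N$ of $F$ is \emph{admissible} if it has no element of length $1$ or $2$. In that case the Cayley graph $\Gamma_N$ of $F/N$ with respect to $S$ is simple and $k$-regular. Every word traces a path in $\Gamma_N$ starting at the identity.

We treat three \emph{models} at once. For a Cayley graph $\Gamma$, a vertex $g$ and $p\in(0,1)$ we define $\tau_p(g)$ as follows.
\begin{itemize}
\item In the \emph{bond model} it is the probability that $g$ lies in the open cluster of the identity, when edges are open independently with probability $p$.
\item In the \emph{site model} it is the same probability, when the identity is open and the other vertices are open independently with probability $p$.
\item In the \emph{walk model} it is the sum of $p^{|\gamma|}$ over all self-avoiding paths $\gamma$ from the identity to $g$.
\end{itemize}
Put $\sigma=1$ in the site model and $\sigma=0$ in the other two. The \emph{susceptibility} $\chi_p(\Gamma)=\sum_g\tau_p(g)$ is nondecreasing in $p$, and strictly increasing where it is finite. The \emph{critical point} of an infinite Cayley graph is
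\[
p_*(\Gamma)=\sup\{p:\chi_p(\Gamma)<\infty\}.
\]
In the walk model $p_*=1/\mu$. In the two percolation models $p_*$ equals $p_c^{\rm bond}$ and $p_c^{\rm site}$ respectively, by the sharpness of the phase transition on transitive graphs \cite{AV}.

From now on one of the three models is fixed. Whenever we consider the susceptibility of a quotient $\Gamma_N$ of a tree group of degree $k$ we assume $(k-1)p<1$, and we write $\chi(N)=\chi_p(\Gamma_N)$. In each model the susceptibility of the tree is
\[
\chi_k=\sum_{w\in F}p^{|w|}=\frac{1+p}{1-(k-1)p},\qquad\text{so that}\qquad 1-\frac1{\chi_k}=kq,\quad\text{where } q=\frac p{1+p}.
\]
The \emph{deficiency} of $N$ is
\[
\delta(N)=\frac1{\chi(N)}-\frac1{\chi_k}.
\]

\section{Susceptibility and Covering Maps}
In this section we estimate, from above and from below, how much the susceptibility drops when relators are added.

\subsection{Exploration}
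Order $F$ by length, and words of equal length lexicographically. Let $(\eps_w)_{w\ne1}$ be independent coins, each equal to $1$ with probability $p$ and to $0$ otherwise. Let $\T$ be the set of words all of whose nonempty prefixes have coin $1$. Then $\E|\T|=\chi_k$.

Given an admissible $N$, we go through $F$ in order and \emph{accept} some words. The empty word is accepted. A word $w$ is a \emph{candidate} if its parent is accepted. A candidate $w$ is \emph{blocked} if $wN=vN$ for some earlier word $v$ which is
\begin{itemize}
\item accepted, in the bond model;
\item empty or a candidate, in the site model;
\item a prefix of $w$, in the walk model.
\end{itemize}
A candidate is accepted if it is not blocked and $\eps_w=1$. Let $C\subset\T$ be the set of accepted words and let $Z$ be the number of blocked candidates.

\begin{lem}\label{lem:explore}
One has $\E|C|=\chi(N)$ and $\delta(N)=q\,\E Z/\chi(N)$. In particular $\chi(N)\le\chi_k$.
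\end{lem}

\begin{proof}
In the walk model $C$ consists of the words of $\T$ that trace self-avoiding paths, so $\E|C|=\chi(N)$.

In the percolation models, say that an unblocked candidate $w$ with parent $w'$ \emph{tests} the edge $\{w'N,wN\}$, respectively the vertex $wN$. By the blocking rules accepted words have distinct images, and nothing is tested twice. We may therefore use the coins as the states of the tested objects and give independent states to the untested ones. The result is Bernoulli percolation on $\Gamma_N$, and the open cluster of the identity is the image of $C$. Again $\E|C|=\chi(N)$.

Each word of $\T\setminus C$ has exactly one prefix which is a blocked candidate. Whether $w$ is a blocked candidate depends only on the coins of earlier words. Given that it is, the expected number of words of $\T$ with prefix $w$ equals $p/(1-(k-1)p)=q\chi_k$. Hence $\chi_k-\chi(N)=q\chi_k\E Z$. Now divide by $\chi_k\chi(N)$.
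\end{proof}

\subsection{The Weight of New Cycles}
For admissible $N\subset N'$ put
\[
W(N,N')=\sum_r(|r|+1)^2p^{|r|},
\]
where $r$ runs over the words outside $N$ that trace a simple cycle in $\Gamma_{N'}$. This quantity takes the place of the Weyl pseudometric, and Theorem~\ref{thm:upper} is our counterpart of the continuity of entropy in \cite{LaS}.

\begin{thm}\label{thm:upper}
For admissible $N\subset N'$ one has
\[
|\delta(N')-\delta(N)|\le|\chi(N)-\chi(N')|\le\chi_k^3\,p^{-\sigma}\,W(N,N').
\]
\end{thm}

\begin{proof}
The first inequality holds because susceptibilities are at least $1$. Run both explorations with the same coins, obtaining $C$ and $C'$. Suppose that $C\neq C'$ and let $w$ be the first word that belongs to just one of them. Up to $w$ the two explorations have the same candidates, and a word blocked for $N$ is blocked for $N'$. So $w\in C$, and $w$ is blocked for $N'$. Let $v$ be the earliest word that blocks it. Then $r=v^{-1}w\in N'\setminus N$.

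The words on the segment of the tree from $v$ to $w$, with $w$ excluded, have distinct images in $\Gamma_{N'}$. Indeed, in the bond model they are accepted, in the site model each is empty or an unblocked candidate, and in the walk model they are prefixes of an accepted word. Thus $r$ traces a simple cycle in $\Gamma_{N'}$.

Let $u$ be the longest common prefix of $v$ and $w$. For given $r$ and $u$ there are at most $|r|$ possible pairs $(v,w)$. Together $v$ and $w$ have $|u|+|r|$ nonempty prefixes. All of these have coin $1$, except possibly $v$ in the site model. For a fixed pair, this condition on the coins has probability at most $p^{|u|+|r|-\sigma}$, and given it the expected size of $\T$ is at most $(|u|+|r|+1)\chi_k$. Since $C,C'\subset\T$, we obtain
\[
|\chi(N)-\chi(N')|\le\chi_k\,p^{-\sigma}\sum_r|r|\,(|r|+1)\,p^{|r|}\sum_{u\in F}(|u|+1)p^{|u|},
\]
with $r$ as in the definition of $W$. Splitting $u$ into a prefix and a suffix shows that the last sum is at most $\chi_k^2$.
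\end{proof}

The next lemma is a quantitative form of the lifting argument in \cite[Theorem 1]{BS}. A strict inequality between thresholds under covering maps was proved in \cite{MS}.

\begin{lem}\label{lem:lower}
Let $N\subset N'$ be admissible. In the walk model $\chi(N)-\chi(N')\ge\sum_rp^{|r|}$, where $r$ runs over the words outside $N$ that trace a simple cycle in $\Gamma_{N'}$. In the percolation models
\[
\chi(N)-\chi(N')\ge p\,\PP(A),
\]
where $A$ is the event that some word of $N'\setminus N$ traces an open path in $\Gamma_{N'}$.
\end{lem}

\begin{proof}
A word which is self-avoiding in $\Gamma_{N'}$ is self-avoiding in $\Gamma_N$. Each word $r$ in the sum is self-avoiding in $\Gamma_N$ but not in $\Gamma_{N'}$. This proves the first claim.

For percolation, run the exploration for $N'$, with accepted set $C'$. Each unblocked candidate determines also an edge, respectively a vertex, of $\Gamma_N$. These objects are distinct, because their projections to $\Gamma_{N'}$ are. Give them the states of the corresponding coins, and give all remaining objects of $\Gamma_N$ fresh independent states. This is Bernoulli percolation on $\Gamma_N$, and the cluster of the identity contains the $|C'|$ vertices $wN$ with $w\in C'$.

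Let $A'$ be the event that there are $w,v\in C'$ and $s\in S$ with $wsN'=vN'$ and $wsN\ne vN$. In the bond model we require in addition that the edge $\{wN',vN'\}$ was not tested. This event is determined by the exploration.

We claim that $A\subset A'$. If every edge of an open closed path satisfied $wsN=vN$, its lift to $\Gamma_N$ would stay in the image of $C'$ and would be closed. So on $A$ some open edge has $wsN\neq vN$. In the bond model this edge is untested, since a tested open edge joins an accepted word to its parent and so satisfies $ws=v$.

On $A'$ choose the first such triple $(w,v,s)$. The vertex $wsN$ lies over $vN'$ and differs from $vN$, so it is not in the image of $C'$. In the site model its state is fresh, and in the bond model the state of the edge $\{wN,wsN\}$ is fresh. Hence $wsN$ belongs to the cluster with conditional probability at least $p$. Therefore $\chi(N)\ge\chi(N')+p\,\PP(A')$.
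\end{proof}

\section{Free Products}
Here we reduce the realization of a critical point to an additive problem about deficiencies. The computation is that of \cite{Ko} for percolation and of \cite{GM} for walks. A free product is always generated by the union of the generating sets of its factors.

\begin{lem}\label{lem:free}
Let $N_i$ be an admissible subgroup of a tree group $F_i$ of degree $k_i$, with $(k_i-1)p<1$, for $1\le i\le m$. Suppose that $d\ge\sum_ik_i$ is an integer and
\[
\sum_{i=1}^m\delta(N_i)=dq-1.
\]
Then there is a $d$-regular Cayley graph $\Gamma$ with $p_*(\Gamma)=p$.
\end{lem}

\begin{proof}
The group $\Z/2\Z$ has degree $1$ and deficiency $0$. After adding copies of it we may assume that $\sum_ik_i=d$. Let $\Gamma$ be the Cayley graph of the free product of the groups $F_i/N_i$.

If $g=g_1\cdots g_n$ is in normal form, then a self-avoiding path from the identity to $g$ passes in order through the cut vertices $g_1\cdots g_j$. Between two consecutive ones it stays in a single coset of a factor. So for every $t\le p$ we have $\tau_t(g)=\prod_j\tau_t(g_j)$, with each term computed in the corresponding factor.

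Put $\psi_i(t)=1-1/\chi_t(\Gamma_{N_i})$, so that $\chi_t(\Gamma_{N_i})-1=\sum_{j\ge1}\psi_i(t)^j$. Summing over normal forms, and splitting an arbitrary sequence of indices into maximal constant runs, we get
\[
\chi_t(\Gamma)=\sum_{n\ge0}\ \sum_{i_1\ne i_2\ne\dots\ne i_n}\ \prod_{j=1}^n\big(\chi_t(\Gamma_{N_{i_j}})-1\big)=\sum_{n\ge0}\Big(\sum_i\psi_i(t)\Big)^n .
\]
Now $\sum_i\psi_i(p)=\sum_i(k_iq-\delta(N_i))=1$, and each $\psi_i$ is strictly increasing. Hence $\chi_t(\Gamma)$ is finite for $t<p$ and infinite for $t=p$.
\end{proof}

\section{Configurations of Relators}
The goal of this section is Theorem~\ref{thm:fill}, which says that deficiencies fill an interval. Throughout the section $b\ge1$,
\[
F=\langle a,x_1,\dots,x_b\mid a^2\rangle,\qquad k=2b+1,\qquad 2bp\le0.8 .
\]
Thus $p\le0.4$ and $\chi_k\le7$. A constant is \emph{absolute} if it depends on neither $b$ nor $p$.

\subsection{A Small Cancellation Family}
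Call the $2b$ words $ax_iax_i^2$ and $ax_i^2ax_i$ \emph{blocks}. Let $U_n$ be the set of all products of $n$ blocks, so that $|U_n|=(2b)^n$. For $u\in U_n$ put
\[
r_u=(ax_1^3u)(ax_1^4u)\cdots(ax_1^{102}u).
\]
This word is cyclically reduced and has length $\ell_n=500n+5350$. A \emph{configuration} is a subset $D$ of $\bigcup_{n\ge n_1}U_n$, where $n_1\ge9$ is an absolute constant fixed in the proof of Lemma~\ref{lem:one}. Let $N_D$ be the normal closure of $\{r_u:u\in D\}$.

Call the subwords $ax_1^ja$ with $j\ge3$ \emph{markers}. Two consecutive markers, together with the word between them, determine both $u$ and the position in the cyclic word $r_u$. A common subword of a relator and the inverse of a relator has length at most $1$. So a piece of $r_u$ contains at most one marker, and its length is at most $10n+312<\ell_n/24$.

The involution $a$ causes no trouble. Consider the graph with two vertices, one edge labelled $a$ between them, and loops $x_1,\dots,x_b$ at both vertices. Each $r_u$ contains $a$ an even number of times, so it traces a closed path from either vertex. Attach $2$-cells along both paths for every $u\in D$. We get a $C'(1/24)$ complex whose universal cover has $1$-skeleton $\Gamma_{N_D}$.

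We use the following standard facts about simply connected $C'(1/6)$ complexes; see \cite[Chapter V]{LS} and \cite{MW,Wi}. They apply to this universal cover and to reduced disc diagrams over it.
\begin{itemize}
\item The boundary of each $2$-cell is a simple cycle.
\item The intersection of two distinct $2$-cells is empty, a vertex, or a single piece.
\item Every nonempty closed path without backtracking contains more than half of the boundary of some $2$-cell.
\end{itemize}
By the last fact $N_D$ is admissible, and $r_u\notin N_D$ whenever $u\notin D$.

\subsection{One Relator and All Relators}
We first bound the effect of a single relator. The proof counts van Kampen diagrams, in the spirit of \cite{Ol}.

\begin{lem}\label{lem:one}
There are absolute constants $n_1$ and $C_0$ such that for every configuration $D$, every $n\ge n_1$ and every $u\in U_n$ one has
\[
\chi(N_D)-\chi(N_{D\cup\{u\}})\le C_0\,1.7^n\,p^{\ell_n-1}.
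\]
\end{lem}

\begin{proof}
Let $r$ be a word counted in $W(N_D,N_{D\cup\{u\}})$. It bounds a reduced diagram, which is a disc because $r$ traces a simple cycle. Let $f$ be the number of faces and let $m_1,\dots,m_f$ be their perimeters. Since $r\notin N_D$, some face is labelled by $r_u$. We let it be the first one, so $m_1=\ell_n$.

\emph{The length of $r$.} Two faces share at most one arc, and no face is adjacent to itself. So adjacency defines a simple planar graph on the faces. Every such graph has a vertex of degree at most $5$. Hence the faces $2,\dots,f$ can be ordered so that each is adjacent to at most five later ones.

Charge each inner arc to the earlier of its two faces, counting the first face as the latest of all. The first face is never charged, and every other face is charged at most six times. Inner arcs are pieces, so
\begin{equation}\label{eq:length}
|r|\ge\sum_{i=1}^fm_i-2\cdot6\sum_{i=2}^f\frac{m_i}{24}=\ell_n+\frac12\sum_{i=2}^fm_i .
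\end{equation}

\emph{The number of diagrams.} If $f=1$ there are at most $2\ell_n$ words $r$. If $f\ge2$, erase the vertices of degree $2$. By Euler's formula this leaves a planar map with at most $3f$ edges, and the number of rooted planar maps with $e$ edges is at most $12^e$ \cite{Tu}. The word $r$ is determined by this map, the choice of the first face, the relator on each face, the way each relator is placed on its face, and the base point.

If the $i$-th face has $c_i$ corners in the map, then the number of placements on it is at most
\[
2m_i\binom{m_i}{c_i}\le2m_i\cdot1.001^{m_i}\cdot1000^{c_i},
\]
and $\sum_ic_i\le6f$. There are $|r|$ base points, and $|r|(|r|+1)^2\le\prod_i(m_i+1)^3$. Combining this with \eqref{eq:length} we get, for an absolute constant $K$,
\[
W(N_D,N_{D\cup\{u\}})\le(\ell_n+1)^4(1.001p)^{\ell_n}\sum_{f\ge1}K^fY^{f-1},
\]
where
\[
Y=\sum_{j\ge n_1}(2b)^j(\ell_j+1)^4\big(1.001\,p^{1/2}\big)^{\ell_j}.
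\]

Since $2b\le1/p$, $j\le\ell_j/500$ and $p\le0.4$, the $j$-th term of $Y$ is at most $(\ell_j+1)^4\,0.7^{\ell_j}$. So we can fix an absolute $n_1\ge9$ with $KY\le1/2$. As $1.001^{500}<1.7$, we conclude that $W(N_D,N_{D\cup\{u\}})$ is at most an absolute constant times $1.7^np^{\ell_n}$. Theorem~\ref{thm:upper} gives the claim.
\end{proof}

Next we bound from below the joint effect of all relators of one length. Put
\[
v_n=\tfrac12(2b)^np^{\ell_n+1}.
\]

\begin{lem}\label{lem:all}
If $n\ge n_1$ and $D$ is a configuration disjoint from $U_n$, then
\[
\chi(N_D)-\chi(N_{D\cup U_n})\ge v_n.
\]
\end{lem}

\begin{proof}
The words $r_u$ with $u\in U_n$ lie outside $N_D$ and trace simple cycles of length $\ell_n$ in $\Gamma_{N_{D\cup U_n}}$. In the walk model the claim follows at once from Lemma~\ref{lem:lower}.

In the percolation models let $A_u$ be the event that the cycle $r_u$ is open, so $\PP(A_u)\ge p^{\ell_n}$. Two of these cycles meet in a vertex or in a piece. Therefore
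\[
\sum_{u'\ne u}\PP(A_{u'}\mid A_u)\le(2b)^np^{\ell_n/2}\le1.
\]
The Bonferroni inequality gives $\PP(\bigcup_uA_u)\ge\frac12\sum_u\PP(A_u)\ge\frac12(2b)^np^{\ell_n}$, and Lemma~\ref{lem:lower} applies.
\end{proof}

\subsection{Filling an Interval}
The following greedy construction resembles the one by which a path of Toeplitz configurations is built in \cite{LaS}.

\begin{thm}\label{thm:fill}
Suppose that $n_0\ge n_1$ and
\begin{equation}\label{eq:overlap}
(2b/1.7)^{n_0}\ge C_0\,p^{-502}.
\end{equation}
Then every number in $[0,p^{\ell_{n_0}+1}]$ equals $\delta(N_D)$ for some configuration $D$.
\end{thm}

\begin{proof}
Since $\ell_{n+1}=\ell_n+500$ and $2b>1.7$, condition \eqref{eq:overlap} implies
\begin{equation}\label{eq:steps}
C_0\,1.7^np^{\ell_n-1}\le v_{n+1}\qquad\text{for all }n\ge n_0 .
\end{equation}
Fix $y\in[\chi_k-v_{n_0},\chi_k]$. We construct increasing configurations $D_n\subset\bigcup_{j<n}U_j$, for $n\ge n_0$, such that
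\[
y\le\chi(N_{D_n})\le y+v_n .
\]
Start with $D_{n_0}=\emptyset$. Given $D_n$, add the elements of $U_n$ to it one at a time. By Lemma~\ref{lem:all}, once all of them are added the susceptibility is at most $y$. Let $D_{n+1}$ be the last configuration in this chain whose susceptibility is at least $y$.

If $D_{n+1}=D_n\cup U_n$, its susceptibility equals $y$. Otherwise one more relator takes the susceptibility below $y$, and Lemma~\ref{lem:one} together with \eqref{eq:steps} gives $\chi(N_{D_{n+1}})\le y+v_{n+1}$. This completes the inductive step.

Let $D=\bigcup_nD_n$. Then $N_D=\bigcup_nN_{D_n}$. The series $\sum_{r\in F}(|r|+1)^2p^{|r|}$ converges, so $W(N_{D_n},N_D)\to0$. Since $v_n\to0$, Theorem~\ref{thm:upper} yields $\chi(N_D)=y$.

As $y$ runs over $[\chi_k-v_{n_0},\chi_k]$, the deficiency $1/y-1/\chi_k$ runs over an interval containing $[0,v_{n_0}/49]$. Finally $v_{n_0}/49\ge p^{\ell_{n_0}+1}$, because $(2b)^{n_0}\ge2^9$.
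\end{proof}

\section{Realization of Critical Points}
\subsection{Graphs of a Given Degree}
A single factor provided by Theorem~\ref{thm:fill} is enough to produce an interval of critical points.

\begin{thm}\label{thm:degree}
For every $d\ge4$ there is $\eps_d>0$ such that, in each of the three models, every $p\in[1/(d-1),1/(d-1)+\eps_d]$ is the critical point of a $d$-regular Cayley graph.
\end{thm}

\begin{proof}
Take $b=1$, so that $k=3$, and choose $n_0\ge n_1$ with $(2/1.7)^{n_0}\ge C_0(d-1)^{502}$. For every $p\in[1/(d-1),0.4]$ Theorem~\ref{thm:fill} shows that all numbers in $[0,(d-1)^{-\ell_{n_0}-1}]$ are deficiencies. If $p$ is close enough to $1/(d-1)$, then
\[
dq-1=\frac{(d-1)p-1}{1+p}
\]
is one of these numbers. Lemma~\ref{lem:free} completes the proof.
\end{proof}

\subsection{Corrections at the Coarse Scales}
For a general $p$ the number $dq-1$ is of order $p$, which is far larger than the interval in Theorem~\ref{thm:fill}. The next two propositions cover the scales in between.

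\begin{prop}\label{prop:clique}
There is an absolute constant $C_2$ with the following property. If $p$ is small enough and $0\le e<q$, then there is an admissible subgroup $N$ of a tree group of degree at most $0.8/p$ such that $0\le e-\delta(N)\le C_2p^{2-\sigma}$.
\end{prop}

\begin{proof}
Let $m=\lfloor0.4/p\rfloor$ and let $F$ be free on $x_1,\dots,x_m$. Then $k=2m$, and $kp\to0.8$ and $\chi_k\to5$ as $p\to0$. For $0\le j\le m$ let $N_j$ be the kernel of the homomorphism
\[
F\to\Z/(2m+1)\Z*\langle x_{j+1},\dots,x_m\rangle
\]
that sends $x_i$ to the residue $i$ for $i\le j$ and to $x_i$ for $i>j$. We have $\{1\}=N_0\subset\dots\subset N_m$. The graph $\Gamma_{N_m}$ is complete on $k+1$ vertices, and all $N_j$ are admissible.

\emph{The steps are small.} A word in $N_j\setminus N_{j-1}$ has length $t\ge3$, contains $x_j^{\pm1}$ and lies in $N_m$. In a word of $N_m$ any one letter is determined by the others. So there are at most $2tk^{t-2}$ such words of length $t$, and
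\[
W(N_{j-1},N_j)\le p^2\sum_{t\ge3}2t(t+1)^2\,0.8^{t-2}.
\]
By Theorem~\ref{thm:upper} we get $|\delta(N_j)-\delta(N_{j-1})|\le C_2p^{2-\sigma}$.

\emph{The total is large.} We claim that $\delta(N_m)\ge q$ for small $p$. By Lemma~\ref{lem:explore} this amounts to $\E Z\ge\chi(N_m)$ for the exploration of the complete graph.

In the walk model an accepted word of length $j\ge1$ has $j-1$ blocked children. Hence
\[
\E Z=\sum_{j\ge2}(j-1)\,k(k-1)\cdots(k-j+1)\,p^j\longrightarrow\sum_{j\ge2}(j-1)\,0.8^j=16,
\]
while $\chi(N_m)\le\chi_k\to5$.

In the percolation models, let $v$ and $w$ be accepted words such that $v$ is earlier than $w$ and is not its parent. Then the child of $w$ with the same image as $v$ is a blocked candidate. So $Z\ge(|C|-1)(|C|-2)/2$, and by Jensen's inequality
\[
\E Z\ge\tfrac12(\chi(N_m)-1)(\chi(N_m)-2).
\]
If $\delta(N_m)<q$ held along a sequence $p\to0$, then $\chi(N_m)$ would tend to $5$ and this lower bound would tend to $6$. That is a contradiction, and the claim follows.

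It remains to take $N=N_j$ for the largest $j$ with $\delta(N_j)\le e$. By the claim $j<m$, so the bound on the steps applies.
\end{proof}

\begin{prop}\label{prop:girth}
For all $\ell\ge3$ and $M>0$ there are a tree group of some degree $k$, an admissible subgroup $N$ and a constant $C_\ell$, all independent of $p$, such that for all small $p$ one has
\[
Mk\,p^{\ell-\sigma}\le\delta(N)\le C_\ell\,p^{\ell-\sigma}.
\]
\end{prop}

\begin{proof}
We first find $N$ which has no nontrivial element shorter than $\ell$ and has $T\ge2Mk$ elements of length $\ell$. For $\ell=3$ take a large complete graph as in the previous proof, for which $T=k(k-1)$.

For $\ell\ge4$ take a large prime $m>\ell$ and the free group on the letters $x_{j,i}$, where $1\le j\le\ell$ and $i\in\Z/m\Z$. Let $N$ be the normal closure of the $m^2$ words
\[
x_{1,u+v}\,x_{2,u+2v}\cdots x_{\ell,u+\ell v},\qquad u,v\in\Z/m\Z .
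\]
Here $k=2\ell m$ and $T\ge m^2$. The relators are positive words, and each pair of cyclically consecutive letters occurs only once. So the link of the vertex in the presentation complex is a simple bipartite graph, and interior vertices of reduced diagrams have degree at least $4$.

A shortest nontrivial word $r\in N$ bounds a reduced diagram which is a disc. Suppose that it has $f$ faces, $V$ interior vertices and $E$ interior edges. Then $V-E+f=1$ and $4V\le2E$, whence $E\le2f-2$. Therefore $|r|=\ell f-2E\ge(\ell-4)f+4\ge\ell$.

Now fix $N$ and let $p\to0$. Theorem~\ref{thm:upper}, applied to $\{1\}\subset N$, gives $\delta(N)=O(p^{\ell-\sigma})$.

For the lower bound let $w\in N$ have length $\ell$, and let $\tilde w$ be its prefix of length $\ell-\sigma$. Distinct words $w$ give distinct words $\tilde w$. With probability $(1-o(1))p^{\ell-\sigma-1}$ the set $\T$ consists exactly of the proper prefixes of $\tilde w$. In that case all of them are accepted, since blocking one would produce a nontrivial element of $N$ shorter than $\ell$.

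The candidate $\tilde w$ is then blocked. In the bond and walk models it is blocked by the empty word, and in the site model by the inverse of the last letter of $w$. So $\E Z\ge(1-o(1))Tp^{\ell-\sigma-1}$. Lemma~\ref{lem:explore} gives $\delta(N)\ge(1-o(1))Tp^{\ell-\sigma}$.
\end{proof}

\subsection{The Realization of All Small Values}
We now put the scales together.

\begin{thm}\label{thm:small}
There is $p_0>0$ such that, in each of the three models, every $p\in(0,p_0]$ is the critical point of a Cayley graph of degree $\lceil1/p\rceil+1$.
\end{thm}

\begin{proof}
We first make the choices that do not depend on $p$. Let $n_0=\max\{n_1,1005\}$ and $\Lambda=\ell_{n_0}+1$. Let $C_2$ be as in Proposition~\ref{prop:clique}. For $\ell=3,\dots,\Lambda+2$ in turn, apply Proposition~\ref{prop:girth} with $M=10\Lambda C_{\ell-1}$. This gives a subgroup $N^{(\ell)}$, a degree $k_\ell$ and a constant $C_\ell$.

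Let $p$ be small. Put $d=\lceil1/q\rceil=\lceil1/p\rceil+1$ and $e=dq-1$, so that $0\le e<q$. By Lemma~\ref{lem:free} it suffices to write $e$ as a sum of deficiencies of factors whose degrees add up to at most $d$.

Proposition~\ref{prop:clique} provides a factor of degree at most $0.8/p$ which leaves a remainder $e_2\in[0,C_2p^{2-\sigma}]$.

Suppose that $3\le\ell\le\Lambda+2$ and that the current remainder is $e_{\ell-1}\in[0,C_{\ell-1}p^{\ell-1-\sigma}]$. Take $\lfloor e_{\ell-1}/\delta(N^{(\ell)})\rfloor$ copies of the factor given by $N^{(\ell)}$. They leave a remainder $e_\ell\in[0,C_\ell p^{\ell-\sigma}]$, and their total degree is at most
\[
k_\ell\cdot\frac{C_{\ell-1}p^{\ell-1-\sigma}}{10\Lambda C_{\ell-1}k_\ell\,p^{\ell-\sigma}}=\frac1{10\Lambda p}.
\]
These $\Lambda$ steps use a total degree of at most $0.1/p$. The last remainder satisfies $e_{\Lambda+2}\le C_{\Lambda+2}p^{\Lambda+1}\le p^\Lambda$.

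Finally let $b=\lceil p^{-1/2}\rceil$. For small $p$ we have $2bp\le0.8$ and
\[
(2b/1.7)^{n_0}\ge p^{-502.5}\ge C_0p^{-502}.
\]
By Theorem~\ref{thm:fill} there is a factor of degree $2b+1$ whose deficiency is exactly $e_{\Lambda+2}$. The degrees of all the factors add up to at most $0.9/p+2b+1$, which is less than $d$ for small $p$.
\end{proof}

\begin{rem}
By Lemma~\ref{lem:explore} every $d$-regular Cayley graph has $p_*\ge1/(d-1)$, so the degree in Theorem~\ref{thm:small} is optimal. Equivalently, for all large $d$ the critical points of $d$-regular Cayley graphs cover the whole interval $[1/(d-1),1/(d-2))$ between two consecutive values of regular trees.
\end{rem}

\begin{rem}
The constants $p_0$ and $\eps_d$ obtained above are extremely small. For percolation, \cite{PS} shows that $(0,p_0]$ cannot be replaced by $(0,1)$, and we do not determine the best $p_0$. Our argument also leaves open whether Theorem~\ref{thm:degree} holds for $d=3$, since it needs a proper free factor of degree at least $3$.
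\end{rem}

\end{document}
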